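\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}
\newcommand{\MI}{\mathcal I}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Entropy spectra of higher rank groups]{Poisson suspensions with random intensity and the entropy spectra of higher rank groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
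We determine the set of Furstenberg entropies of ergodic stationary actions for semisimple groups over arbitrary local fields, with the exception of $Sp(p,q)$, $p\ne q$, and $F_4^{-20}$. The same answer holds for their lattices equipped with Furstenberg measures. A finite first moment is assumed in both cases. The actions are built from Poisson measures, and their Gaussian counterparts, whose intensity is directed by a random flag. We then show that for lattices the hypothesis on the measure cannot be removed. Every lattice in $PGL_d(\R)$, $d\ge3$, carries a symmetric random walk of finite entropy for which the Nevo--Zimmer theorem fails and which has a stationary random subgroup that is infinite and of infinite index.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Furstenberg entropy: nonsingular and stationary}
Let $\Gamma$ be a locally compact second countable group. Let $\kappa$ be an \emph{admissible} probability on $\Gamma$: its support generates $\Gamma$ as a closed semigroup and one of its convolution powers is absolutely continuous. A probability $\nu$ on a standard Borel $\Gamma$-space $X$ is \emph{stationary} if $\int g\nu\,d\kappa(g)=\nu$. Its \emph{Furstenberg entropy} is
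\[
h_\kappa(X,\nu):=\int_\Gamma D(g\nu\,\|\,\nu)\,d\kappa(g),
\]
where $D$ is the Kullback--Leibler divergence. The \emph{entropy spectrum} $\Ent(\Gamma,\kappa)$ is the set of entropies of ergodic stationary actions. The problem of finding this set goes back to Nevo and Zimmer \cite{NZ00}.

If stationarity is replaced by nonsingularity, small entropies exist exactly when property (T) fails \cite{BHT,Da,AIM}. Danilenko, Kosloff and Roy showed that in this case all positive values are obtained by scaling the intensity of one nonsingular Poisson suspension \cite[Theorem H]{DKR}. They also found two obstacles to using such suspensions in the stationary problem. A stationary Poisson measure is invariant \cite[Theorem F]{DKR}, and every nonsingular Poisson action of a Kazhdan group has an absolutely continuous invariant probability \cite[Theorem G]{DKR}.

In the stationary problem, Nevo proved that $0$ is isolated in the spectrum of a Kazhdan group \cite{Ne}. Bowen computed the spectrum of the simple random walk on a free group \cite{Bo}. His method, based on invariant random subgroups, was developed in \cite{HT,HY,RY,BZ,BO}. The work closest to ours is that of Brieussel and Zheng \cite{BZ}. They refined the structure theorem of Nevo and Zimmer \cite{NZ02} into an upper bound for the spectrum of any real semisimple group. They proved that the bound is attained for $SL_d(\R)$, when $\kappa$ has compact support and bounded density, and for finite entropy discretizations of such $\kappa$ on lattices. They asked about the other simple groups.

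We answer this question, apart from two families, and we do so over all local fields. The two obstacles above are avoided by making the intensity random and by working in the fibers over a flag variety. We also show that the rigidity behind the answer is lost for some random walks on lattices.

\subsection{Main results}
Let $G=\prod_i\mathbf G_i(k_i)$ be a finite product, where $k_i$ is a local field and $\mathbf G_i$ is a connected, isotropic, almost $k_i$-simple group. Let $P$ be a minimal parabolic subgroup and $\Delta$ the set of simple relative roots. For $I\subset\Delta$ let $P_I$ be the standard parabolic subgroup, so that $P_\emptyset=P$ and $P_\Delta=G$. A root $\alpha\in I$ is \emph{isolated in $I$} if it has no neighbor in $I$ in the Dynkin diagram. We put
\[
I^\circ:=I\setminus\{\text{roots isolated in }I\}.
\]

Let $\Gamma$ be $G$ or a lattice in $G$. An admissible $\kappa$ on $\Gamma$ is a \emph{Furstenberg measure} if its Poisson boundary is $G/P$, with harmonic measure in the $G$-invariant measure class. Every admissible measure on $G$ is of this kind \cite{Fu63,BS}; for lattices see \cite{Fu71}. We write $h_I$ for the entropy of the harmonic measure on $G/P_I$. Moments refer to the word length $|\cdot|$ of a compact generating set of $G$.

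\begin{mainthm}\label{A}
Suppose that no factor of $G$ is locally isomorphic to $Sp(p,q)$ with $p\ne q$ or to $F_4^{-20}$. Let $\Gamma$ be $G$ or a lattice in $G$, and let $\kappa$ be a Furstenberg measure on $\Gamma$ with finite first moment. Then
\[
\Ent(\Gamma,\kappa)=\bigcup_{I\subset\Delta}[h_I,h_{I^\circ}].
\]
\end{mainthm}

The theorem applies, for instance, to $SO(p,q)$, $SU(p,q)$, all complex simple groups, and all simple groups over non-archimedean fields. Some exclusion is necessary, since for $Sp(n,1)$, $n\ge2$, and $F_4^{-20}$ the formula contradicts Nevo's theorem. We do not determine the spectra of the excluded groups. Here is an explicit case of Theorem~\ref{A} for a Kazhdan group.

\begin{mainthm}\label{B}
Let $k$ be a non-archimedean local field with residue field of order $q$. Let $\Gamma<PGL_3(k)$ act simply transitively on the vertices of the building (see \cite{CMSZ}), and let $\kappa$ define the simple random walk on these vertices. Then
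\[
\Ent(\Gamma,\kappa)=\{0\}\cup\big[\tfrac34h,\,h\big],\qquad h=\frac{2(q^2-1)}{q^2+q+1}\log q.
\]
\end{mainthm}

One inclusion in Theorem~\ref{A} comes from the following stationary counterpart of \cite[Theorem H]{DKR}, in which $\Gamma$ is arbitrary. Boundaries and skew products are defined in Section~\ref{sec:stat}.

\begin{mainthm}\label{C}
Let $M$ be a real or complex hyperbolic space, or a locally finite semi-regular tree with degrees at least $3$, and let $o\in M$. Let $(Z,\nu_Z)$ be a $\kappa$-boundary and $\sigma:\Gamma\times Z\to\Isom(M)$ a Borel cocycle with
\[
C_\sigma:=\iint d(\sigma(g,z)o,o)\,d\nu_Z(z)\,d\kappa(g)<\infty .
\]
If $Z':=Z\times_\sigma\partial M$ is a $\kappa$-boundary extending $Z$, then
\[
[h_\kappa(Z),h_\kappa(Z')]\subset\Ent(\Gamma,\kappa).
\]
\end{mainthm}

For trees and real hyperbolic spaces, the intermediate actions are mixtures of Poisson measures and the parameter is the scaling of the intensity. The other inclusion extends the restrictions found in \cite{BZ} from $\R$ to all local fields. We deduce it from the dichotomy of Nevo--Zimmer and Bader--Boutonnet--Houdayer \cite{NZ02,BBH}.

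\begin{mainthm}\label{D}
Let $\Gamma$ be $G$ or a lattice in $G$, and let $\kappa$ be a Furstenberg measure. For every ergodic stationary space $(X,\nu)$ there is $I\subset\Delta$ such that $G/P_I$ is a factor of $X$ and the boundary map $G/P\to\Prob(X)$ factors through $G/P_{I^\circ}$. In particular, $h_I\le h_\kappa(X,\nu)\le h_{I^\circ}$.
\end{mainthm}

For lattices in real groups, $G/P$ is a boundary for every admissible $\kappa$ \cite{BQ}, so the numbers $h_I$ are always defined. It is natural to ask whether the above rigidity holds for all $\kappa$. It does not.

\begin{mainthm}\label{E}
Let $\Gamma$ be a lattice in $G=PGL_d(\R)$, $d\ge3$, and let $\varepsilon>0$. There are a symmetric, fully supported probability $\kappa$ on $\Gamma$ of finite Shannon entropy and a $\kappa$-boundary $(X,\nu)$ such that:
\begin{itemize}
\item $X$ is the space of subgroups of $\Gamma$ with the conjugation action, and $\nu$-almost every subgroup is infinite and of infinite index;
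\item $0<h_\kappa(X,\nu)<\varepsilon\min_{I\ne\Delta}h_I$.
\end{itemize}
In particular, $\nu$ is not invariant, and for $\varepsilon\le1$ no $G/P_I$ with $I\ne\Delta$ is a factor of $X$.
\end{mainthm}

Thus for $SL_3(\mathbb Z)$ the Nevo--Zimmer dichotomy and the invariance of stationary random subgroups, both proved for Furstenberg measures in \cite{BH}, fail for some random walk. So does the formula of Theorem~\ref{A}. By \cite{CFFT} the Poisson boundary of this walk is still $G/P$, so the conclusion of Margulis' factor theorem fails for its harmonic measure. Our measures have heavy tails. We do not know whether a finitely supported example exists.

Several ideas are borrowed. Working in the fibers over $G/P_I$ comes from \cite{NZ00,BZ}. On a tree, our noisy observation of a ray is the detection problem of \cite{ACHZ}, and it is close to the nonsingular actions of \cite{AIM}. Bounds on information that are linear in the strength of the signal are classical \cite{GSV}. Theorem~\ref{E} combines the record times of \cite{FHTV,EK} with inductive ping-pong in the style of \cite{MS}. Records were used to build boundaries in spaces of amenable subgroups in \cite{CGS}.

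\subsection{Sections overview}
Section~\ref{sec:stat} fixes the notation. In Section~\ref{sec:noise} we construct the Poisson and Gaussian measures, and in Section~\ref{sec:int} we use them to prove Theorem~\ref{C}. Theorem~\ref{D} is proved in Section~\ref{sec:res}, and Theorems~\ref{A} and~\ref{B} in Section~\ref{sec:spec}. Section~\ref{sec:sing} contains the proof of Theorem~\ref{E} and depends only on Section~\ref{sec:stat}. The Appendix lists the properties (I1)--(I4) of mutual information that we use.

\section{Stationary actions and boundaries}\label{sec:stat}

Let $(\Omega,\PP):=(\Gamma^{\mathbb N},\kappa^{\mathbb N})$, with coordinates $g_1,g_2,\dots$ and shift $\theta$. Put $w_n:=g_1\cdots g_n$. We write $\MI$ for mutual information. Suppose that a random point $\mathsf x$ of a $\Gamma$-space $X$ has law $\nu$, and has conditional law $g_1\nu$ given $g_1$. Then $\nu$ is stationary and
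\begin{equation}\label{eq:info}
h_\kappa(X,\nu)=\MI(g_1;\mathsf x).
\end{equation}

A \emph{$\kappa$-boundary} is a standard Borel $\Gamma$-space $Z$ with a measurable map $\mathsf z:\Omega\to Z$ such that $\mathsf z=g_1\cdot(\mathsf z\circ\theta)$ a.s. The law $\nu_Z$ of $\mathsf z$ is stationary. It is ergodic because $\theta$ is. The Poisson boundary $(B,\mathsf b)$ is the largest $\kappa$-boundary.

Every stationary measure $\nu$ on $X$ is quasi-invariant and is the barycenter of an equivariant \emph{boundary map} $\beta:B\to\Prob(X)$; see \cite[\S2]{BS}. If $\mathsf x$ has conditional law $\beta(\mathsf b)$ given the whole path, then \eqref{eq:info} holds.

Let $L$ be a group acting on a space $F$, and let $\sigma:\Gamma\times Z\to L$ be a cocycle, that is, $\sigma(gg',z)=\sigma(g,g'z)\sigma(g',z)$. The \emph{skew product} $Z\times_\sigma F$ is $Z\times F$ with the action $g(z,y)=(gz,\sigma(g,z)y)$.

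\section{Poisson and Gaussian noise on hyperbolic spaces}\label{sec:noise}

Let $M$ be as in Theorem~\ref{C}; a tree is identified with its vertex set. Put $\overline M:=M\cup\partial M$ and $L:=\Isom(M)$.

We consider Polish convex cones $F$ on which $L$ acts continuously and linearly. Such a cone comes with a vector space $F'$ of continuous linear functionals that generates its Borel $\sigma$-algebra.

\begin{defn}
A \emph{noise} on $M$ is a family $(Q^t_v)_{t>0,\,v\in\overline M}$ of probabilities on such a cone $F$ with the following properties.
\begin{enumerate}
\item[(N1)] $lQ^t_v=Q^t_{lv}$ for $l\in L$, and $v\mapsto Q_v^t$ is weakly continuous.
\item[(N2)] $Q_v^t*Q_v^s=Q_v^{t+s}$.
\item[(N3)] There is a continuous injection $\iota:\overline M\to F$ such that the image of $Q^t_v$ under $y\mapsto y/t$ tends to $\delta_{\iota(v)}$ as $t\to\infty$.
\item[(N4)] $D(Q^t_x\,\|\,Q^t_{x'})\le\frac t2\,d(x,x')$ for $x,x'\in M$.
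\item[(N5)] For $f,f'\in F'$ and $t>0$,
$\sup_v|\Cov_{Q^t_v}(e^{if\circ l^{-1}},e^{if'})|\to0$ as $l\to\infty$ in $L$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:noise}
Every such $M$ carries a noise.
\end{prop}

\begin{proof}
\emph{Trees and real hyperbolic spaces.} Let $W$ be the locally compact space of open half-spaces of $M$. For a tree these are the oriented edges. Let $A_v\subset W$ consist of the half-spaces that contain all points of $M$ near $v\in\overline M$. There is an $L$-invariant Radon measure $m$ on $W$ with $m(A_x\triangle A_{x'})=d(x,x')$ for $x,x'\in M$. For a tree it is half the counting measure, and for hyperbolic space it is given by Crofton's formula \cite{Ro}.

Let $F$ be the cone of Radon measures on $W$ with the vague topology, and let $F':=C_c(W)$. Put
\[
\iota(v):=\mu_v:=(1+1_{A_v})\,m,\qquad Q^t_v:=(t\mu_v)^*,
\]
where $\mu^*$ denotes the Poisson measure of intensity $\mu$. Thus $Q^t_{lo}$ is the image of $(t\mu_o)^*$ under the nonsingular Poisson suspension of $l$, in the sense of \cite{DKR}. We have
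\begin{equation}\label{eq:char}
\int e^{if}\,dQ^t_v=\exp\Big(t\int_W(e^{if}-1)\,d\mu_v\Big),\qquad f\in C_c(W).
\end{equation}
The hyperplanes whose closure contains a given $v\in\overline M$ form a null set. Hence $v\mapsto 1_{A_v}$ is continuous into $L^1_{\rm loc}(m)$. It is injective, because two distinct points are separated by a nonempty open set of hyperplanes. Now (N1)--(N3) follow from \eqref{eq:char}.

For equivalent intensities with $\phi=d\mu'/d\mu$ one has
$D(\mu^*\|\mu'^*)=\int(\phi-1-\log\phi)\,d\mu$; see \cite[\S3]{DKR}. In our case the integral is carried by $A_x\triangle A_{x'}$, where its density with respect to $m$ is $t(1-\log2)$ or $t(2\log2-1)$. Both numbers are less than $t/2$, which gives (N4).

Let $E,E'$ be the supports of $f,f'$. By \eqref{eq:char}, the covariance in (N5) is at most $\exp(8t\,m(lE\cap E'))-1$ in modulus. Suppose that $l_jo\to\zeta\in\partial M$. A half-space lying in infinitely many of the sets $l_jE$ is bounded by a hyperplane whose closure contains $\zeta$; in a tree there is no such half-space. Hence $m(l_jE\cap E')\to0$, and (N5) follows.

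\emph{Complex hyperbolic spaces.} There is a map $j$ from $M$ to a real Hilbert space with $\|j(x)-j(x')\|^2=d(x,x')$ \cite{FH}. So there is a centered Gaussian field $\mathsf B$ on $M$ with $\E(\mathsf B(x)-\mathsf B(x'))^2=d(x,x')$. It has a continuous version by Kolmogorov's criterion.

Let $F:=C(M)/\R$, and let $F'$ consist of the finitely supported signed measures of total mass zero. The law of $\mathsf B$ in $F$ is $L$-invariant. The map $\iota(x):=-\frac12d(\cdot,x)\in F$ extends, by Busemann functions, to a continuous equivariant injection of $\overline M$. Let $Q_v^t$ be the law of $t\iota(v)+\sqrt t\,\mathsf B$. Then (N1)--(N3) are clear. Modulo constants,
\[
\iota(x)-\iota(x')=\langle j(\cdot),j(x)-j(x')\rangle ,
\]
so (N4) follows from the Cameron--Martin formula.

The covariance in (N5) is at most $|e^{tc}-1|$ in modulus, where $c:=\E[f(l^{-1}\mathsf B)f'(\mathsf B)]$. This $c$ is a fixed linear combination of terms
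\[
\big(d(lx,y)-d(lx,y')\big)-\big(d(lx',y)-d(lx',y')\big).
\]
If $l_jo\to\zeta\in\partial M$, both brackets tend to the same difference of Busemann functions at $\zeta$. Hence $c\to0$ as $l\to\infty$.
\end{proof}

\section{Interpolation between two boundaries}\label{sec:int}

We work in the setting of Theorem~\ref{C} and fix a noise on $M$. Let $(\mathsf z,\zeta):\Omega\to Z\times\partial M$ be the map that makes $Z'$ a boundary. Put $\mathsf z_n:=\mathsf z\circ\theta^n$ and $l_n:=\sigma(w_n,\mathsf z_n)$. Then
\begin{equation}\label{eq:cocycle}
\begin{gathered}
\mathsf z=w_n\mathsf z_n,\qquad \zeta=l_n\cdot(\zeta\circ\theta^n),\qquad l_n=l_1\cdot(l_{n-1}\circ\theta),\\
\E\,d(l_no,o)\le nC_\sigma .
\end{gathered}
\end{equation}
Note that $l_n$ is a function of $g_1,\dots,g_n$ and $\mathsf z$.

\begin{lem}\label{lem:conv}
Either $\zeta$ is a function of $\mathsf z$, or $l_no\to\zeta$ in probability.
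\end{lem}

\begin{proof}
Let $\rho_z$ be the conditional law of $\zeta$ given $\mathsf z=z$. Conditioning on $g_1,\dots,g_n,\mathsf z$ is the same as conditioning on $g_1,\dots,g_n,\mathsf z_n$, and it gives $\zeta$ the law $l_n\rho_{\mathsf z_n}$. This is a martingale, and it converges a.s.\ to $\delta_\zeta$.

If $\rho_{\mathsf z}$ is a Dirac mass, then a.s.\ so is $\rho_{\mathsf z_1}$. By ergodicity of $\theta$, this event has probability $0$ or $1$. In the second case $\zeta$ is a function of $\mathsf z$.

In the first case, given $\delta>0$, choose a compact set $\mathcal K\subset\Prob(\partial M)$ without Dirac masses such that $\PP(\rho_{\mathsf z_n}\in\mathcal K)>1-\delta$. This probability does not depend on $n$. It is now enough to prove the following deterministic statement: if $\rho_j\in\mathcal K$ and $\gamma_j\in L$ satisfy $\gamma_j\rho_j\to\delta_\zeta$, then $\gamma_jo\to\zeta$.

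Passing to a subsequence, assume that $\rho_j\to\rho\in\mathcal K$ and $\gamma_j^{\pm1}o\to\zeta^\pm\in\overline M$. If $\zeta^+\in M$, then a subsequence of $(\gamma_j)$ converges in $L$ and $\rho$ is a Dirac mass, which is false. So $\zeta^\pm\in\partial M$, and $\gamma_j\to\zeta^+$ uniformly on compact subsets of $\partial M\setminus\{\zeta^-\}$. Since $\rho\ne\delta_{\zeta^-}$, the limit of $\gamma_j\rho_j$ has an atom at $\zeta^+$. Thus $\zeta^+=\zeta$.
\end{proof}

In the first case of Lemma~\ref{lem:conv} we have $h_\kappa(Z')=h_\kappa(Z)$, and there is nothing to prove. We therefore assume that $l_no\to\zeta$ in probability.

For $t\ge0$ let $\mathsf y_t\in F$ have conditional law $Q^t_\zeta$ given the path, with $\mathsf y_0:=0$. Let $\nu_t$ be the law of
\[
\mathsf x_t:=(\mathsf z,\mathsf y_t)\in X:=Z\times_\sigma F .
\]

\begin{lem}\label{lem:erg}
The measure $\nu_t$ is stationary and ergodic, and its entropy is $h(t):=\MI(g_1;\mathsf x_t)$.
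\end{lem}

\begin{proof}
We may assume $t>0$. Equip $\Omega\times F$ with the measure $\PP(d\omega)Q^t_{\zeta(\omega)}(dy)$ and put $\Theta(\omega,y):=(\theta\omega,l_1^{-1}y)$. By (N1) and \eqref{eq:cocycle}, $\Theta$ preserves this measure and $\Theta(\omega,y)$ is independent of $g_1$. Also $\mathsf x_t=g_1\cdot(\mathsf x_t\circ\Theta)$. So \eqref{eq:info} applies, and it remains to show that $\Theta$ is ergodic.

Composition with $\Theta$ preserves $L^2(\PP)$ and its orthogonal complement. The only invariant functions in $L^2(\PP)$ are the constants. The complement is the closed span of the functions
\[
u(\omega,y)=a(\omega)\Big(e^{if(y)}-\int e^{if}dQ^t_{\zeta(\omega)}\Big),\qquad \|a\|_\infty\le1,\ f\in F'.
\]
For two such functions $u,u'$ we have
\[
|\langle u\circ\Theta^n,u'\rangle|\le\E\,\big|\Cov_{Q^t_\zeta}(e^{if\circ l_n^{-1}},e^{if'})\big| .
\]
This tends to $0$ by (N5), since $l_n\to\infty$ in probability. Hence the complement contains no nonzero invariant function.
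\end{proof}

The next lemma is the main estimate. We compare the observation of the boundary point $\zeta$ with observations of the interior points $l_no$, to which (N4) applies.

\begin{lem}\label{lem:lip}
For $t\ge0$ and $s>0$ we have $h(t+s)\le h(t)+sC_\sigma/2$.
\end{lem}

\begin{proof}
Write $\mathsf x:=\mathsf x_t$. Given the path and $\mathsf x$, let $\mathsf u_n$ have law $Q^s_{l_no}$ and let $\mathsf u_\infty$ have law $Q^s_\zeta$. Put
\[
J_n:=\MI(g_1,\dots,g_n;\mathsf u_n\mid\mathsf x),\qquad J_0:=0 .
\]
The conditional law of $\mathsf u_n$ given $g_1,\dots,g_n,\mathsf x$ is $Q^s_{l_no}$. So (I3), (N4) and \eqref{eq:cocycle} give
\[
J_n\le\E\,D(Q^s_{l_no}\,\|\,Q^s_o)\le nsC_\sigma/2 .
\]
By the chain rule (I2),
\[
J_n=\MI(g_1;\mathsf u_n\mid\mathsf x)+\MI(g_2,\dots,g_n;\mathsf u_n\mid\mathsf x,g_1).
\]
In the last term we may replace $\mathsf x$ by $g_1^{-1}\mathsf x$ and $\mathsf u_n$ by $l_1^{-1}\mathsf u_n$, because $l_1$ is a function of $(g_1,\mathsf x)$. The tuple $(g_2,\dots,g_n,g_1^{-1}\mathsf x,l_1^{-1}\mathsf u_n)$ is independent of $g_1$ and has the law of $(g_1,\dots,g_{n-1},\mathsf x,\mathsf u_{n-1})$. So the last term equals $J_{n-1}$. Therefore $J_n=\sum_{j\le n}\MI(g_1;\mathsf u_j\mid\mathsf x)$, and
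\[
\liminf_{n\to\infty}\MI(g_1;\mathsf x,\mathsf u_n)=h(t)+\liminf_{n\to\infty}\MI(g_1;\mathsf u_n\mid\mathsf x)\le h(t)+sC_\sigma/2 .
\]

Give $Z$ any Polish topology inducing its Borel structure. By (N1), the triple $(g_1,\mathsf x,\mathsf u_n)$ converges in law to $(g_1,\mathsf x,\mathsf u_\infty)$. By (I4),
\[
\MI(g_1;\mathsf x,\mathsf u_\infty)\le h(t)+sC_\sigma/2 .
\]
Finally, by (N2), $(g_1,\mathsf z,\mathsf y_t+\mathsf u_\infty)$ has the law of $(g_1,\mathsf x_{t+s})$. It remains to apply (I1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
The endpoints of the interval are entropies of boundaries, so they lie in the spectrum. Let $h_\kappa(Z)<a<h_\kappa(Z')$. We have $h(0)=h_\kappa(Z)$. By (N3), $(g_1,\mathsf z,\mathsf y_t/t)$ converges in law to $(g_1,\mathsf z,\iota(\zeta))$ as $t\to\infty$. So $\liminf_{t\to\infty}h(t)\ge h_\kappa(Z')$ by (I4).

Hence $t_*:=\inf\{t:h(t)>a\}$ is finite, and it is positive by Lemma~\ref{lem:lip}. Applying that lemma on the left of $t_*$ gives $h(t_*)\le a$. Applying it on the right gives $h(t_*)\ge a$. By Lemma~\ref{lem:erg}, $a\in\Ent(\Gamma,\kappa)$.
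\end{proof}

\section{Restrictions on the spectrum}\label{sec:res}

\subsection{Parabolic subgroups}
We use the following standard facts \cite{BT,Ti}. The spaces $G/P_I$ are compact, and $P_I\cap P_{I'}=P_{I\cap I'}$.

To a connected subset $J\subset\Delta$ corresponds an almost simple subgroup $S_J$ of relative rank $|J|$, with minimal parabolic subgroup $R_J:=S_J\cap P$. As $J$ runs over the connected components of $I$, the groups $S_J$ commute with one another and are normal in the Levi subgroup of $P_I$. The product map identifies
\begin{equation}\label{eq:fiber}
P_I/P_{I'}=\prod_J S_J/(S_J\cap P_{I'}),\qquad I'\subset I .
\end{equation}
In particular, $P_{I^\circ}$ is generated by $P$ and the groups $S_J$ with $|J|\ge2$.

For $\alpha\in\Delta$ let $M_\alpha$ be the symmetric space or the Bruhat--Tits tree of the rank one group $S_{\{\alpha\}}$. If $\alpha$ is isolated in $I$, then $P_I$ acts on $S_{\{\alpha\}}$ through its Levi quotient. This gives a continuous homomorphism $p_\alpha:P_I\to\Isom(M_\alpha)$, and $P_I/P_{I\setminus\{\alpha\}}=\partial M_\alpha$ as $P_I$-spaces.

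We call $\alpha$ \emph{exceptional} if $M_\alpha$ is a quaternionic or octonionic hyperbolic space of dimension at least two over its algebra. This happens exactly when the field is $\R$ and $2\alpha$ is a root of multiplicity $3$ or $7$. By the tables of restricted roots \cite[Chapter X]{He}, exceptional roots occur only in $Sp(p,q)$ with $p\ne q$ and in $F_4^{-20}$.

\subsection{The structure theorem}
The following dichotomy is due to Nevo and Zimmer \cite{NZ02} over $\R$, and to Bader, Boutonnet and Houdayer \cite{BBH} over all local fields. We state its commutative case.

\begin{thm}\label{thm:NZ}
Let $S$ be the group of $k$-points of a connected almost $k$-simple group of $k$-rank at least $2$ over a local field $k$. Let $R$ be a minimal parabolic subgroup and $m_1$ a quasi-invariant probability on $S/R$. Let $S$ act continuously on a compact metrizable space $Y$, and let $\lambda$ be an $R$-invariant probability on $Y$ such that $\int s\lambda\,dm_1(sR)$ is $S$-ergodic. Then either $\lambda$ is $S$-invariant, or there are a proper parabolic subgroup $Q\supset R$ and a Borel map $\phi:Y\to S/Q$ with $\phi_*(s\lambda)=\delta_{sQ}$ for a.e.\ $sR$.
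\end{thm}

\begin{prop}\label{prop:struct}
Let $G$ act continuously on a compact metrizable space $Y$, and let $m$ be a quasi-invariant probability on $G/P$. Let $\lambda$ be a $P$-invariant probability on $Y$ such that $\int b\lambda\,dm(b)$ is $G$-ergodic. Then there is $I\subset\Delta$ such that:
\begin{enumerate}
\item some Borel map $\phi:Y\to G/P_I$ satisfies $\phi_*(b\lambda)=\delta_{bP_I}$ for a.e.\ $b\in G/P$;
\item $\lambda$ is $P_{I^\circ}$-invariant.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\mathsf b$ with law $m$, and then $\mathsf y$ with law $\mathsf b\lambda$. Let $\rho_y$ be the conditional law of $\mathsf b$ given $\mathsf y=y$. The joint law of $(\mathsf b,\mathsf y)$ is quasi-invariant, so for each $g$ the measures $g\rho_y$ and $\rho_{gy}$ are equivalent for a.e.\ $y$. The class of $\rho_y$ does not depend on the choice of $m$.

Let $Y_I$ be the set of $y$ for which $\rho_y$ is carried by one fiber of $G/P\to G/P_I$. It is invariant mod $0$, hence null or conull. Since $Y_I\cap Y_{I'}=Y_{I\cap I'}$ and $Y_\Delta=Y$, there is a smallest $I$ for which $Y_I$ is conull. This $I$ satisfies (1).

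Let $J$ be a connected component of $I$ with $|J|\ge2$. We must show that $S:=S_J$ preserves $\lambda$. Write \eqref{eq:fiber} as $P_I/P=S/R\times S'/R'$, where $S'$ is the product of the groups attached to the other components. Take quasi-invariant probabilities $m_1,m_2$ on the two factors and put
\[
\bar\lambda:=\int s'\lambda\,dm_2(s'R').
\]
This measure is $R$-invariant, because $S$ commutes with $S'$.

Let $c:G/P_I\to G$ be a Borel section. We may choose $m$ to be the law of $c(\mathsf z)ss'P$, where $\mathsf z\in G/P_I$, $sR$ and $s'R'$ are independent, $\mathsf z$ has a quasi-invariant law, and the other two have laws $m_1$ and $m_2$. Then $\mathsf y=c(\mathsf z)\mathsf y_0$, where $\mathsf y_0$ has conditional law $ss'\lambda$. Given $sR$ alone, $\mathsf y_0$ has law $s\bar\lambda$. By (1), $\mathsf y$ determines $\mathsf z$ and $\mathsf y_0$.

Suppose that $\bar\lambda$ is not $S$-invariant. Let $e$ be an $S$-invariant Borel map on $Y$ that gives the ergodic decomposition of $\int s\bar\lambda\,dm_1$, and let $\bar\lambda_e$ be the conditional measures of $\bar\lambda$ on its fibers. Almost every $\bar\lambda_e$ is $R$-invariant, and the measures $\int s\bar\lambda_e\,dm_1$ are the ergodic components. A positive measure set of the $\bar\lambda_e$ are not $S$-invariant.

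Apply Theorem~\ref{thm:NZ} to these components. Since $e(\mathsf y_0)$ is a function of $\mathsf y_0$, we find $J'\subsetneq J$ such that, with positive probability, the conditional law of $sR$ given $\mathsf y_0$ is carried by one fiber of $S/R\to S/(S\cap P_{J'})$. By \eqref{eq:fiber}, the set $Y_{(I\setminus J)\cup J'}$ is then not null. This contradicts the minimality of $I$. So $\bar\lambda$ is $S$-invariant.

Finally, $m_2$ is carried by the open Bruhat cell of $S'/R'$, so there are $a_n\in S'$ with $a_nm_2\to\delta_{R'}$. Then $a_n\bar\lambda\to\lambda$ weakly. Each $a_n\bar\lambda$ is $S$-invariant, and hence so is $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
Let $\beta:G/P\to\Prob(X)$ be the boundary map. We use that a standard Borel $G$-space embeds equivariantly in a compact metrizable one \cite[2.1.19]{Zi}. We also use that $\beta$ can be made strictly equivariant on a conull invariant set \cite[B.5]{Zi}. If $\Gamma=G$, the first assertion is then Proposition~\ref{prop:struct} applied to $\lambda:=\beta(eP)$.

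If $\Gamma$ is a lattice, consider the induced space $Y:=G\times_\Gamma X$ and put
\[
\widetilde\beta(b):=\int_{G/\Gamma}[g,\beta(g^{-1}b)]\,d(g\Gamma)\in\Prob(Y),
\]
where $[g,\cdot]$ identifies $X$ with the fiber over $g\Gamma$. This map is $G$-equivariant. The harmonic measure is equivalent to $m$, so the barycenter of $\widetilde\beta$ lies in the induced measure class, which is ergodic. Apply Proposition~\ref{prop:struct} to $\widetilde\beta(eP)$.

By (1) and Fubini's theorem, for a.e.\ $g$ the map $\psi(x):=g^{-1}\phi([g,x])$ satisfies $\psi_*\beta(b)=\delta_{bP_I}$ for a.e.\ $b$. So $G/P_I$ is a factor of $X$. By (2), for each $q\in P_{I^\circ}$ we have $\beta(gqP)=\beta(gP)$ for a.e.\ $g$. So $\beta$ factors through $G/P_{I^\circ}$.

For the inequalities, let $\mathsf b\in G/P$ be the limit point of the walk and let $\mathsf x$ have conditional law $\beta(\mathsf b)$. Then $\mathsf bP_I$ is a function of $\mathsf x$, and $\mathsf x$ is conditionally independent of $g_1$ given $\mathsf bP_{I^\circ}$. Now use \eqref{eq:info} and (I1).
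\end{proof}

\section{The entropy spectrum}\label{sec:spec}

The realization of entropy values does not require a Furstenberg measure. The next proposition applies, for example, to every finitely supported admissible measure on a Zariski dense discrete subgroup of a real group.

\begin{prop}\label{prop:real}
Let $\Gamma$ be a closed subgroup of $G$. Let $\kappa$ be an admissible measure on $\Gamma$ with finite first moment for which $G/P$ is a $\kappa$-boundary. If $\alpha$ is isolated in $I$ and is not exceptional, then $[h_I,h_{I\setminus\{\alpha\}}]\subset\Ent(\Gamma,\kappa)$.
\end{prop}

\begin{proof}
Let $Z:=G/P_I$, and let $c:Z\to G$ be a Borel section with relatively compact image. Put
\[
\sigma(g,z):=p_\alpha\big(c(gz)^{-1}g\,c(z)\big)\in\Isom(M_\alpha).
\]
The map $(z,qP_{I\setminus\{\alpha\}})\mapsto c(z)qP_{I\setminus\{\alpha\}}$, $q\in P_I$, is an isomorphism of $Z\times_\sigma\partial M_\alpha$ onto the boundary $G/P_{I\setminus\{\alpha\}}$.

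When $g$ ranges over a compact generating set of $G$, the elements $c(gz)^{-1}gc(z)$ stay in a compact subset of $P_I$. The cocycle identity therefore gives $d(\sigma(g,z)o,o)\le C|g|$ for a constant $C$. So $C_\sigma<\infty$. As $\alpha$ is not exceptional, Theorem~\ref{C} applies to $M_\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Theorem~\ref{D} shows that the spectrum is contained in the union. Conversely, fix $I$. The value $h_I$ is the entropy of a boundary. Remove the isolated roots of $I$ one at a time. At each step the root removed is still isolated, and by hypothesis it is not exceptional. The intervals given by Proposition~\ref{prop:real} then cover $[h_I,h_{I^\circ}]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $K$ be the stabilizer in $G=PGL_3(k)$ of the base vertex. The $\kappa$-harmonic functions on $\Gamma=G/K$ are the harmonic functions of a bi-$K$-invariant admissible measure on $G$. So $\kappa$ is a Furstenberg measure and its harmonic measure is $K$-invariant. By Theorem~\ref{A}, the spectrum is the union of $\{0\}$ and the two intervals $[h_{\{\alpha\}},h_\emptyset]$, $\alpha\in\Delta$.

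The base vertex has $2N$ neighbors, $N=q^2+q+1$. They correspond to the points and lines of the projective plane over the residue field. A flag in $G/P$ reduces to an incident pair $(p,\ell)$ in this plane. The densities at this flag of the translated harmonic measures are given by the modular characters of the three proper standard parabolic subgroups. For a neighbor corresponding to a point $V$ they are as follows.
\[
\begin{array}{l|c|ccc}
 &\text{number of }V&\mathbb P^2&\text{dual }\mathbb P^2&G/P\\ \hline
V=p&1&q^2&q&q^2\\
V\in\ell,\ V\ne p&q&q^{-1}&q&1\\
V\notin\ell&q^2&q^{-1}&q^{-2}&q^{-2}
\end{array}
\]
For the lines, the two projective planes are interchanged. Averaging $x\log x$ over the $2N$ densities gives
\[
h_\emptyset=\frac{4(q^2-1)}{2N}\log q,\qquad h_{\{\alpha\}}=\frac{3(q^2-1)}{2N}\log q\quad(\alpha\in\Delta).\qedhere
\]
\end{proof}

\section{Random walks without rigidity}\label{sec:sing}

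In this section $\Gamma$ is a lattice in $G=PGL_d(\R)$, $d\ge3$. We use the following classical facts \cite{Ma,BQ}. The group $\Gamma$ is finitely generated and acts minimally on every $G/P_I$. It contains an element $\gamma_0$ whose eigenvalues have distinct moduli. Its normal subgroups are finite or of finite index. The first two statements hold for its finite index subgroups as well.

\subsection{Thin sets}
For $g\in G$ put $\varrho(g):=\|\wedge^2g\|/\|g\|^2$, the ratio of the two largest singular values. Call a subset of $\mathbb P(\R^d)$, or of the dual projective space, \emph{negligible} if almost every hyperplane misses it. Countable unions and projective images of negligible sets are negligible.

\begin{defn}
A set $E\subset\Gamma$ is \emph{thin} if $\sum_{g\in E}\varrho(g)<\infty$ and there are negligible sets $\Xi^+$ and $\Xi^-$ with the following property. Every limit in $\mathbb P(\mathrm{End}\,\R^d)$ of distinct elements of $E$ has the form $\xi\otimes\eta$ with $\xi\in\Xi^+$ and $\eta\in\Xi^-$.
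\end{defn}

The summability already forces such limits to have rank one. Subsets, finite unions and two-sided translates of thin sets are thin. The group $\langle\gamma_0\rangle$ is thin. A finite index subgroup of $\Gamma$ is not thin: the images of its rank one limits form a nonempty closed invariant set, and so fill $\mathbb P(\R^d)$.

\begin{lem}\label{lem:pp}
Let $E\subset\Gamma$ be thin with $e\in E$. There is $s\in\Gamma$ such that the set $\mathcal W$ of all products
\begin{equation}\label{eq:word}
u=s^{\epsilon_0}b_1s^{\epsilon_1}b_2\cdots b_rs^{\epsilon_r},\qquad r\ge0,\quad \epsilon_i=\pm1,\quad b_i\in E,
\end{equation}
in which $b_i\ne e$ whenever $\epsilon_{i-1}\ne\epsilon_i$, is thin.
\end{lem}

\begin{proof}
Represent the elements of $E$ by matrices of norm one. Call a triple $(\epsilon,b,\epsilon')$ \emph{allowed} if $\epsilon=\epsilon'$ or $b\ne e$.

\emph{Step 1: the choice of $s$.} Let $\mathcal F$ be the flag variety of pairs $(p,\ell)$, where $p$ is a vector, $\ell$ is a linear form, and $\ell(p)=0$. We take $p$ and $\ell$ of norm one, up to sign. Consider the set of pairs $\big((p_+,\ell_-),(p_-,\ell_+)\big)\in\mathcal F^2$ such that, for some $c\in(0,1)$,
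\begin{equation}\label{eq:trans}
|\ell_\epsilon(bp_{\epsilon'})|\ge c\qquad\text{for all allowed }(\epsilon,b,\epsilon').
\end{equation}
This is a nonvanishing condition on the compact closure of $E$, so the set is open. It is also conull. Indeed, the limit points $\xi\otimes\eta$ exclude a null set because $\Xi^\pm$ are negligible. Each allowed triple excludes a proper subvariety, because a matrix $b$ with $\ell(bp)=0$ on all of $\mathcal F$ is scalar.

Let $e_1,\dots,e_d$ be an eigenbasis of $\gamma_0$, ordered by decreasing modulus of the eigenvalues. By minimality there are $\gamma_1,\gamma_2\in\Gamma$ such that
\[
(p_+,\ell_-):=\gamma_1(e_1,e_d^*),\qquad (p_-,\ell_+):=\gamma_2^{-1}(e_d,e_1^*),
\]
after normalization, satisfy \eqref{eq:trans}. Put $\Sigma:=\sum_{b\in E}\varrho(b)\ge1$ and fix $0<\delta<c^2/(16\Sigma)$. For $N$ large, the element $s:=\gamma_1\gamma_0^N\gamma_2$ and its inverse are represented by matrices $s_\pm$ with
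\[
\|s_\pm-p_\pm\otimes\ell_\pm\|\le\delta .
\]
In particular $\|\wedge^2s_\pm\|\le2\delta$. From now on a word \eqref{eq:word} stands for the product of these matrices.

\emph{Step 2: summability.} Let $B_\pm$ be the ball of radius $c/2$ about $p_\pm$ in $\R^d$. Let $(\epsilon,b,\epsilon')$ be allowed and let $x\in B_{\epsilon'}$. Then $|\ell_\epsilon(bx)|\ge c/2$, and $s_\epsilon bx$ is within $2\delta$ of $\ell_\epsilon(bx)p_\epsilon$. Since $4\delta/c\le c/2$, we get
\begin{equation}\label{eq:cone}
s_\epsilon bx=\tau x'\qquad\text{with }|\tau|\ge c/2,\quad x'\in B_\epsilon .
\end{equation}
For a word $u$ choose a unit vector $x_u$, depending only on $\epsilon_r$, with $\ell_{\epsilon_r}(x_u)=1$. Then $s_{\epsilon_r}x_u\in B_{\epsilon_r}$, and \eqref{eq:cone} gives $\|ux_u\|\ge\frac12(c/2)^r$. Therefore
\[
\varrho(u)\le\frac{\|\wedge^2u\|}{\|ux_u\|^2}\le\pi(u):=4\Big(\frac2c\Big)^{2r}(2\delta)^{r+1}\prod_{i=1}^r\varrho(b_i).
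\]
Summing over all formal words gives
\[
\sum_u\pi(u)\le16\delta\sum_{r\ge0}(16\delta\Sigma/c^2)^r<\infty .
\]

\emph{Step 3: limit points.} Let distinct words $u_n$ converge projectively to $\xi\otimes\eta$, and put $y_n:=u_nx_{u_n}$. The sine of the angle between $y_n$ and the top singular direction of $u_n$ is at most $\pi(u_n)$, which tends to $0$. So $[y_n]\to\xi$. After passing to a subsequence, one of two cases occurs.

In the first case, $u_n=u\,b^{(n)}u_n'$, where $u$ is a fixed word, the $u_n'$ are words, and the $b^{(n)}\in E$ are distinct and converge to some $\xi'\otimes\eta'$. By \eqref{eq:cone}, $y_n$ is proportional to $ub^{(n)}x_n'$ with $x'_n\in B_\pm$, and $\|b^{(n)}x_n'\|\ge c/2$. Hence $\xi=u\xi'\in u\Xi^+$. The union of these countably many sets is negligible.

In the second case, the words $u_n$ converge letter by letter to an infinite word. Let $u$ be a prefix of it of the form \eqref{eq:word}. For large $n$, the vector $y_n$ is proportional to $uy$, where $y=b_{r+1}x'$ with $x'\in B_\pm$. Here $\|y\|\le2$, and $\|uy\|\ge\frac12(c/2)^{r+1}$ by \eqref{eq:cone}. The sine of the angle between $uy$ and $ux_u$ is therefore at most
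\[
\frac{2\|\wedge^2u\|}{\|uy\|\,\|ux_u\|}\le\frac4c\,\pi(u).
\]
So $\xi$ lies within distance $O(\pi(u))$ of $[ux_u]$ for infinitely many words $u$. A random hyperplane meets a ball of radius $t$ with probability $O(t)$. By the Borel--Cantelli lemma, the set of all such $\xi$ is negligible.

The hypothesis \eqref{eq:trans} is symmetric under transposition, so the same argument applies to $\eta$.
\end{proof}

\begin{cor}\label{cor:pp}
Let $\Lambda<\Gamma$ be a thin subgroup and let $A\subset\Gamma$ be finite. There is $s\in\Gamma$ such that the group $\Lambda'$ generated by $\Lambda$ and the conjugates $v^{-1}s^{-\epsilon}\Lambda s^\epsilon v$, where $v\in A$ and $\epsilon=\pm1$, is thin.
\end{cor}

\begin{proof}
We may assume $e\in A$. Apply Lemma~\ref{lem:pp} to $E:=A\Lambda A^{-1}$. Write an element of $\Lambda'$ as
\[
\lambda_0\prod_{i=1}^n(v_i^{-1}s^{-\epsilon_i}\lambda_i's^{\epsilon_i}v_i)\lambda_i,\qquad \lambda_i,\lambda_i'\in\Lambda,\quad v_i\in A,
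\]
with $n$ minimal. Then $\lambda'_i\ne e$. If $\epsilon_i=\epsilon_{i+1}$, then also $v_i\lambda_iv_{i+1}^{-1}\ne e$, since otherwise two adjacent factors merge. So the element lies in $E\cup E\mathcal WE$. Multiplying it on each side by a suitable $s^{\pm1}$ gives a word \eqref{eq:word}. Hence $\Lambda'$ is contained in the union of the four thin sets $s^{\pm1}\mathcal Ws^{\pm1}$.
\end{proof}

\begin{lem}\label{lem:start}
There is a finitely generated thin subgroup $\Lambda_1<\Gamma$ that preserves no probability on any $G/P_I$ with $I\ne\Delta$.
\end{lem}

\begin{proof}
All $\Gamma$-orbits in these spaces are infinite. By compactness there is a finite $A\subset\Gamma$ with $|Ax|>d!$ for every point $x$ of each of them. Let $\Lambda_1$ be given by Corollary~\ref{cor:pp} for $\langle\gamma_0\rangle$ and $A$.

A probability invariant under $s^{-1}\gamma_0s$ is carried by the set $\Phi$ of fixed points of this element, and $|\Phi|\le d!$. So a $\Lambda_1$-invariant probability would be carried by $\bigcap_{v\in A}v^{-1}\Phi$, which is empty.
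\end{proof}

\subsection{The random walk}

\begin{proof}[Proof of Theorem~\ref{E}]
\emph{Step 1: the measures.} Let $\kappa_0$ be uniform on a finite symmetric generating set of $\Lambda_1$. Let $(a_k)_{k\ge1}$ list every element of $\Gamma$ infinitely often. We define elements $s_k$ and thin subgroups $\Lambda_1\subset\Lambda_2\subset\cdots$ inductively. Let $A_k$ be the set of products of at most $k^2$ elements of
\[
\supp\kappa_0\cup\{a_j^{\pm1},s_j^{\pm1}:j<k\}.
\]
Corollary~\ref{cor:pp}, applied to $\Lambda_k$ and $A_k$, gives $s_k$ and a thin group $\Lambda_{k+1}\supset\Lambda_k$ with
\begin{equation}\label{eq:nest}
v^{-1}s_k^{-\epsilon}\Lambda_ks_k^\epsilon v\subset\Lambda_{k+1}\qquad(v\in A_k,\ \epsilon=\pm1).
\end{equation}

Put $p_k:=1/(k(k+1))$, so that $\sum_{j\ge k}p_j=1/k$. For $m\ge2$ let
\[
\kappa_m:=\Big(1-\frac1m\Big)\kappa_0+\sum_{k\ge m}\frac{p_k}2\Big((1-2^{-k})(\delta_{s_k}+\delta_{s_k^{-1}})+2^{-k}(\delta_{a_k}+\delta_{a_k^{-1}})\Big).
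\]
This measure is symmetric and fully supported, and it has finite entropy. We label each step of the walk by the atom in this formula from which it is drawn. A step drawn from the $k$-th summand has \emph{level} $k$, and a step drawn from $\kappa_0$ has level $0$.

\emph{Step 2: records.} A step is a \emph{record} if its level is positive and exceeds all earlier levels. Let $T_1<T_2<\cdots$ be the record times and $k_1<k_2<\cdots$ their levels. A given $k\ge m$ is a record level with probability $kp_k=1/(k+1)$.

Call a record of level $k$ \emph{good} if its step is $s_k^{\pm1}$, and the next step of level at least $k$ comes within $k^2$ steps and has level greater than $k$. The probability that there is a bad record of level $k$ is at most
\[
\frac1{k+1}\Big(2^{-k}+\Big(1-\frac1k\Big)^{k^2}+\frac1{k+1}\Big).
\]
This is summable. So almost surely all but finitely many records are good. Moreover, all records are good with probability at least $1-\delta_m$, where $\delta_m\to0$.

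\emph{Step 3: the random subgroup.} Put $x_i:=w_{T_i-1}$ and $H_i:=x_i\Lambda_{k_i}x_i^{-1}$. If the $i$-th record is good, then $x_{i+1}=x_is_{k_i}^{\pm1}v$ with $v\in A_{k_i}$. So $H_i\subset H_{i+1}$ by \eqref{eq:nest}. The sequence $(H_i)$ is thus eventually increasing. Let
\[
\mathsf H:=\bigcup_j\bigcap_{i\ge j}H_i,
\]
and let $\nu$ be the law of $\mathsf H$ on the space $X$ of subgroups.

Deleting the first step changes only finitely many records. Hence $\mathsf H=g_1(\mathsf H\circ\theta)g_1^{-1}$. The conditional law of $\mathsf H$ given the first $n$ labeled steps is $w_n\nu$, so $w_n\nu\to\delta_{\mathsf H}$. Thus $\mathsf H$ is a function of the unlabeled path, and $(X,\nu)$ is a $\kappa_m$-boundary.

The group $\mathsf H$ contains a conjugate of $\Lambda_1$, so it is infinite. It is an increasing union of thin groups. A finite index subgroup of $\Gamma$ is finitely generated and not thin, so $\mathsf H$ has infinite index.

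If the entropy of $\nu$ were zero, then $\nu$ would be invariant. Since $w_n\nu\to\delta_{\mathsf H}$, it would be the Dirac mass at a normal subgroup. This is impossible, so $h_{\kappa_m}(X,\nu)>0$.

\emph{Step 4: the entropy of $\nu$ is small.} If all records are good, then $\mathsf H\supset H_1\supset\Lambda_1$, because $x_1\in\Lambda_1$. So the set $\mathcal S$ of subgroups containing $\Lambda_1$ has $\nu(\mathcal S)\ge1-\delta_m$.

By stationarity, $dg\nu/d\nu\le1/\kappa_m(g)$ for every $g$. An element $g\in\Lambda_1$ fixes every point of $\mathcal S$, so $dg\nu/d\nu=1$ on $\mathcal S$ and $g\nu(\mathcal S)=\nu(\mathcal S)$. Therefore $D(g\nu\|\nu)\le\log(1/\kappa_m(g))$ for all $g$, and $D(g\nu\|\nu)\le\delta_m\log(1/\kappa_m(g))$ for $g\in\Lambda_1$. Each positive level has at most four atoms, so
\[
h_{\kappa_m}(X,\nu)\le\delta_m\log(2|\supp\kappa_0|)+\sum_{k\ge m}p_k\log\frac4{p_k}.
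\]
The right side tends to $0$ as $m\to\infty$.

\emph{Step 5: the entropies of the flag varieties are not small.} We claim that there is $c>0$ such that, for all $m$ and all $I\ne\Delta$, every $\kappa_m$-stationary measure on $G/P_I$ has entropy at least $c$. Otherwise there are $I\ne\Delta$ and stationary measures $\eta_j$ on $G/P_I$ whose entropies tend to $0$. Since $\kappa_m\ge\frac12\kappa_0$ for all $m$, Pinsker's inequality gives $\|g\eta_j-\eta_j\|\to0$ for every $g\in\supp\kappa_0$. A weak limit of $(\eta_j)$ is then $\Lambda_1$-invariant, contrary to Lemma~\ref{lem:start}.

By Steps 4 and 5, the measure $\kappa:=\kappa_m$ has the required properties when $m$ is large. The last assertion of the theorem holds because entropy does not increase under factors.
\end{proof}

\section{Appendix}

For random variables $\mathsf a,\mathsf b$ with values in standard Borel spaces, the \emph{mutual information} $\MI(\mathsf a;\mathsf b)\in[0,\infty]$ is the divergence of their joint law from the product of its marginals. The conditional information $\MI(\mathsf a;\mathsf b\mid\mathsf c)$ is the average of the same quantity for the conditional laws given $\mathsf c$. The following properties are standard; see \cite{Gr}.
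\begin{enumerate}
\item[(I1)] If $\mathsf a$ and $\mathsf c$ are conditionally independent given $\mathsf b$, in particular if $\mathsf c$ is a function of $\mathsf b$, then $\MI(\mathsf a;\mathsf c)\le\MI(\mathsf a;\mathsf b)$.
\item[(I2)] $\MI(\mathsf a;\mathsf b,\mathsf c)=\MI(\mathsf a;\mathsf b)+\MI(\mathsf a;\mathsf c\mid\mathsf b)$. The same holds after conditioning every term on a further variable.
\item[(I3)] For any fixed probability $Q$, one has $\MI(\mathsf a;\mathsf b\mid\mathsf c)\le\E\,D(\mathrm{Law}(\mathsf b\mid\mathsf a,\mathsf c)\,\|\,Q)$. Indeed, the right side is the sum of the left side and $\E\,D(\mathrm{Law}(\mathsf b\mid\mathsf c)\,\|\,Q)$.
\item[(I4)] On Polish spaces, if $(\mathsf a_n,\mathsf b_n)\to(\mathsf a,\mathsf b)$ in law, then $\MI(\mathsf a;\mathsf b)\le\liminf_n\MI(\mathsf a_n;\mathsf b_n)$. Indeed, $D(P\|Q)$ is the supremum of $\int f\,dP-\log\int e^f\,dQ$ over bounded continuous functions $f$.
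\end{enumerate}

\end{document}
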